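# Rational points on split quartic del Pezzo surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The strong form of Manin's conjecture says that a smooth quartic del Pezzo surface over $\mathbb Q$ with sixteen rational lines has $B\,\mathcal P(\log B)+O(B^{1-\delta})$ rational points of height at most $B$ off these lines, where $\mathcal P$ has degree five. The literature gives upper and lower bounds of the right order of magnitude. We prove the conjecture for every such surface, with the power saving and with Peyre's leading constant.

## 1 - Introduction

Let $S\subset\mathbb P^4$ be a smooth intersection of two quadrics over $\mathbb Q$ which is *split*, meaning that its sixteen lines are rational. Let $U$ be the complement of the lines, let $H$ be the usual height on $\mathbb P^4(\mathbb Q)$, and define
$$N(B):=\#\{x\in U(\mathbb Q):H(x)\le B\},\qquad Z(s):=\sum_{x\in U(\mathbb Q)}H(x)^{-s}.$$
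Manin's conjecture [11], in its strong form, says that
$$N(B)=B\,\mathcal P(\log B)+O\big(B^{1-\delta}\big)\tag{1}$$
for some $\delta>0$ and some polynomial $\mathcal P$ of degree $5$. Peyre [15] predicts the leading coefficient $\alpha\tau$. Here $\alpha=1/180$ (see [9]) and
$$\tau:=\omega_\infty(S(\mathbb R))\prod_p\Big(1-\frac1p\Big)^6\omega_p(S(\mathbb Q_p)),$$
the $\omega_w$ being the local Tamagawa measures attached to $H$.

Del Pezzo surfaces of degree at least six are toric, and are covered by Batyrev and Tschinkel [1]. In degree five the leading term was found by de la Bretèche [4] for the split surface, with later work by Browning [6], Bernert and Derenthal [2], and Heath-Brown and Loughran [14]. In degree four the only smooth surface for which we know of an asymptotic formula in the literature is a non-split example of de la Bretèche and Browning [5]. For our surfaces, work of Frei, Loughran and Sofos [12] and of Browning and Sofos [7], following upper bounds of Salberger and Leung, gives
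$$B(\log B)^5\ll N(B)\ll B(\log B)^5.$$
Das, Lehmann, Tanimoto and Tosteson [8] have a version of the conjecture over $\mathbb F_q(t)$ for large $q$. As far as we know, none of the results over $\mathbb Q$ in degree four or five saves a power of $B$. We prove

**Theorem.** *For every smooth split quartic del Pezzo surface over $\mathbb Q$ there is a $\delta>0$ for which (1) holds, with $\mathcal P$ of degree $5$ and leading coefficient $\tau/180$. The function $Z(s)$ continues meromorphically to $\Re s>1-\delta$, where its only pole is one of order $6$ at $s=1$.*

The exponent $\delta$ comes from a theorem of Einsiedler, Margulis and Venkatesh [10], and we do not compute it.

The proof fixes the sizes of all the heights of a point at once, as in Peyre [16]. We show that the resulting density of points is almost unchanged by a suitable shift of these sizes. This is enough to continue $Z(s)$, and it means that no main term has to be summed with a power saving.

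We need some standard geometry. Let $K$ be the canonical class. A *marking* is a choice of five disjoint lines $E_1,\dots,E_5$. Contracting them gives points $P_1,\dots,P_5\in\mathbb P^2(\mathbb Q)$, no three collinear. If $\ell$ is the pull-back of a line of $\mathbb P^2$, then $-K=3\ell-\sum E_j$ and the lines of $S$ are
$$E_j,\qquad \ell-E_j-E_k,\qquad 2\ell-\sum E_j.$$
The ten conic classes are $C_j:=\ell-E_j$ and $-K-C_j$. If $C$ is a conic class and $L$ is a line with $L\cdot C=1$, then some marking has $C=C_1$ and $L=E_1$. Let $\mathcal D$ consist of the ten conic classes and the sixteen classes $\ell$. Let $\mathcal N\subset\operatorname{Pic}(S)\otimes\mathbb R$ be the nef cone, cut out by the inequalities $\beta\cdot L\ge0$.

Fix a reference marking. Give $\ell$ the Euclidean height of $\mathbb P^2$, give $C_1,\dots,C_4$ heights pulled back from $\mathbb P^1$, and give $-K$ the height $H$. Extend multiplicatively to heights $H_D$ for all classes $D$, and define $\mathbf h(x)\in\operatorname{Pic}(S)\otimes\mathbb R$ by
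$$\mathbf h(x)\cdot D=\log H_D(x).$$
Off a line $L$ we have $\log H_L=\sum_w\lambda_{L,w}$, a sum of local heights which is bounded below. So $\mathbf h(U(\mathbb Q))$ lies within a bounded distance of $\mathcal N$.

Write $\|F\|$ for the supremum of $|F|$ plus the Lipschitz constant of $F$. For $\mathbf r\in\operatorname{Pic}(S)\otimes\mathbb R$, and $F$ supported in the unit ball of a fixed Euclidean norm, let
$$b(\mathbf r):=-K\cdot\mathbf r,\qquad R_D:=\exp(\mathbf r\cdot D),\qquad c_F(\mathbf r):=\frac1{R_{-K}}\sum_{x\in U(\mathbb Q)}F(\mathbf h(x)-\mathbf r).$$
When $\mathbf r$ is present, $B$ means $R_{-K}$. Implied constants may depend on $S$ and $\epsilon$.

Say that a non-zero $\beta\in\mathcal N$ *admits* a class $D$ if there are a $\delta>0$ and an open cone containing $\beta$ such that
$$c_F(\mathbf r+\eta D)-c_F(\mathbf r)\ll\|F\|\exp(-\delta|\mathbf r|)\tag{2}$$
for all $F$, all $|\eta|\le1$ and all $\mathbf r$ in the cone. In §2 we deduce the theorem from the following three statements, in which $C$ is any conic class and the marking is arbitrary:
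$$\beta\text{ admits }C\text{ if }\beta\cdot(-K-2C)>0\text{ and }\beta\cdot L>0\text{ for all lines with }L\cdot C=1;\tag{3}$$
$$\beta\text{ admits }\ell\text{ if }\beta\cdot\Big(\ell-\sum_{k\ne j}E_k\Big)>0\text{ for all }j;\tag{4}$$
$$-K\text{ admits }C.\tag{5}$$
In §3 we use conic bundles, in the manner of Salberger, to get
$$N(Y)\ll Y^{1+\epsilon}\tag{6}$$
and, for a line $L$, a fixed place $w$ and $T\ge2$,
$$\#\{x\in U(\mathbb Q):|\mathbf h(x)-\mathbf r|\le1,\ \lambda_{L,w}(x)\ge\log T\}\ll B^{1+\epsilon}T^{-1/2}.\tag{7}$$
With these, (3) and (4) are lattice point counts, carried out in §4 and §5.

In the direction $-K$ a conic carries only about one point, so (5) needs something else. Let $G=SL_2(\mathbb R)$ act on row vectors, and give $\Gamma(n)\backslash G$ its invariant probability measure. Let $A\ge2$, and let $\zeta_1,\dots,\zeta_5\in\mathbb Z^2$ be primitive with $\gcd(n,\det(\zeta_i,\zeta_j))\le A$ for $i\ne j$. Let $W$ be supported in the ball of radius $A$ in $(\mathbb R^2)^5$, with $\|W\|\le A$. We claim that, for an absolute $\delta_0>0$,
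$$\int_{\Gamma(n)\backslash G}\ \sum_{\substack{v_1,\dots,v_5\text{ primitive}\\ n\mid\det(v_i,\zeta_i)}}W\Big(\frac{v_1g}{\sqrt n},\dots,\frac{v_5g}{\sqrt n}\Big)dg=\varrho(n)^5\int W+O\big(A^{O(1)}n^{-\delta_0}\big),\tag{8}$$
where $\varrho(n):=\sum_d\mu(d)(d,n)/d^2$. In §6 we show that (8) implies (5), and in §7 we derive (8) from [10]. The use of [10] for multiple correlations of this kind goes back to Björklund, Einsiedler and Gorodnik [3].

## 2 - Proof that (3), (4), (5) $\implies$ the theorem

Let $\beta\ne0$ be nef. The five classes $-K-2C_j$ are pairwise orthogonal and span $K^\perp$. So if $\beta$ is not a multiple of $K$, a conic class $C$ minimising $\beta\cdot C$ has $\beta\cdot(-K-2C)>0$. If (3) does not apply to this $C$, there is a marking with $C=C_1$ and $\beta\cdot E_1=0$. Minimality then gives $\beta\cdot E_j\le0$ for all $j$, so $\beta$ is a multiple of $\ell$ and (4) applies. Together with (5), this shows that every non-zero nef class admits a member of $\mathcal D$.

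The function $c_F$ is locally $O(\|F\|)$ and vanishes outside a bounded distance of $\mathcal N$. By compactness there is therefore a single $\delta>0$ with the following property: for each $\mathbf r$ there is a $D\in\mathcal D$ such that (2) holds, uniformly, at all points within a given bounded distance of $\mathbf r$.

Replacing $\mathbf r$ by $\mathbf r-D$ lowers $b(\mathbf r)$ by at least $2$. We repeat this until $\mathbf r$ is bounded or $c_F(\mathbf r)=0$. The errors are summable, so
$$c_F(\mathbf r)\ll\|F\|.\tag{9}$$

Take a smooth $\phi\ge0$ supported in the unit ball with integral $1$, the measure being that in which $\operatorname{Pic}(S)$ has covolume $1$. Put $F_s(\mathbf y):=\phi(\mathbf y)\exp(-sb(\mathbf y))$. For $\Re s>1$,
$$Z(s)=\int c_{F_s}(\mathbf r)\exp\big((1-s)b(\mathbf r)\big)d\mathbf r.\tag{10}$$
For $0<\eta\le1$ let $\nabla_Dc(\mathbf r):=c(\mathbf r)-c(\mathbf r-\eta D/b(D))$. Then
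$$\big(1-\exp(\eta(1-s))\big)^{26}Z(s)=\int\Big(\prod_{D\in\mathcal D}\nabla_D\Big)c_{F_s}(\mathbf r)\,\exp\big((1-s)b(\mathbf r)\big)d\mathbf r.$$
The operators commute, so at each $\mathbf r$ we may apply first the one for which (2) holds. The differenced function is thus $\ll(1+|s|)\exp(-\delta|\mathbf r|)$ for bounded $\Re s$. Hence the right side is holomorphic and $\ll1+|s|$ in a strip about $\Re s=1$, uniformly in $\eta$.

Take $\eta=1/(1+|s-1|)$ and decrease $\delta$. We see that $Z$ continues to $\Re s\ge1-\delta$ with no pole other than $s=1$, and that $Z(s)\ll|s|$ away from this point.

Now majorise and minorise the indicator of $[0,1]$ by smooth functions agreeing with it outside $[1-\eta,1+\eta]$. Their Mellin transforms are $\ll\eta^{-2}|s|^{-3}$, and equal $1/s+O(\eta)$ near $s=1$. Moving the contour gives
$$N(B)=\operatorname{Res}_{s=1}\frac{Z(s)B^s}{s}+O\big(\eta B^{1+\epsilon}+\eta^{-2}B^{1-\delta}\big).$$
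With $\eta=B^{-\delta/3}$ this is (1) for some polynomial $\mathcal P$.

It remains to find the leading term. Write $c:=c_{F_1}$. We claim that
$$c(t\beta)\to\tau\quad\text{as }t\to\infty\quad\text{for all ample }\beta.\tag{11}$$
For real $s\to1^+$ we have $c_{F_s}=c\,(1+O(s-1))$. So (9), (10), (11) and dominated convergence give
$$(s-1)^6Z(s)\to\tau\int_{\mathcal N}\exp(-b(\mathbf r))d\mathbf r=5!\,\alpha\tau,$$
the last equality being the definition of $\alpha$. The theorem follows.

We first prove (11) with some constant $\gamma$ in place of $\tau$. If every point of a segment $[\beta,\beta']$ parallel to $D$ admits $D$, then $c(t\beta)-c(t\beta')\to0$. The conic classes span, and $-K$ is a sum of two of them. So (5) shows that $c(-tK)$ has a limit $\gamma$, and that $c(t\beta)\to\gamma$ for all $\beta$ close to the ray of $-K$.

Any ample $\beta$ can be written
$$\beta=-a_0K+\sum_{j=1}^5a_jD_j,\qquad D_j\in\{C_j,-K-C_j\},\qquad 2a_j=\beta\cdot(-K-2D_j)\ge0.$$
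If $a_0>0$, then (3) lets us make each positive $a_j$ with $j\ge1$ as small as we like. So $c(t\beta)\to\gamma$ in this case.

A quadratic transformation based at three of the $P_j$ interchanges $C_j$ and $-K-C_j$ for the other two indices, up to relabelling. We may therefore choose the marking so that one of two cases holds.

* All $D_j=-K-C_j$. Then $a_0=\beta\cdot(2\ell-\sum E_j)>0$.
* All $D_j=C_j$. Write $\beta=m\ell+\sum y_jC_j$, where $y_j=\beta\cdot E_j>0$. Since $2\ell=K+\sum C_j$, we have $a_0=-m/2$ and $a_j=y_j+m/2$. The hypothesis of (4) reads $m+y_j>0$. So if $m\ge0$ we may lower $m$ to $-\frac12\min y_j$, which makes $a_0>0$.

Thus $c(t\beta)\to\gamma$ for all ample $\beta$.

To identify $\gamma$, use the reference marking and the coordinates $(\mathbf r\cdot\ell,\mathbf r\cdot E_1,\dots,\mathbf r\cdot E_5)$. Let $\nu=\nu_\infty\prod_p(1-1/p)\nu_p$ be the Tamagawa measure on the adelic points of $\mathbb P^2$, and let $\boldsymbol\lambda(x)$ have entries $\lambda_j(x):=\sum_w\lambda_{E_j,w}(x_w)$. For fixed $\mathbf y\in\mathbb R^5$,
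$$c_\infty(\mathbf y):=\lim_{m\to\infty}c\Big(m\ell+\sum y_jC_j\Big)=\exp\Big(\sum y_j\Big)\iint F_1\big(t,\boldsymbol\lambda(x)-\mathbf y\big)\exp(3t)\,dt\,d\nu(x).$$
Indeed, if the primes $p>p_0$ are omitted from $\boldsymbol\lambda$, this is the equidistribution of $\mathbb P^2(\mathbb Q)$ with respect to $\nu$ (see [15]). The omission affects only points congruent to some $P_j$ modulo some $p>p_0$, and these have density and $\nu$-measure $O(1/p_0)$.

The function $c_\infty$ is bounded and vanishes unless all $y_j\ge-O(1)$. By (4), $c_\infty(t\mathbf y)\to\gamma$ when all $y_j>0$. Hence
$$\gamma=\lim_{\xi\to0^+}\xi^5\int c_\infty(\mathbf y)\exp\Big(-\xi\sum y_j\Big)d\mathbf y=\lim_{\xi\to0^+}\xi^5\int\exp\Big((1-\xi)\sum\lambda_j\Big)d\nu,$$
where we used $\int\phi=1$.

The last integral is an Euler product. For almost all $p$ its factor is $1+5p^{-1-\xi}+O(p^{-2})$, uniformly for $0\le\xi\le1$. Since $-K=3\ell-\sum E_j$, we have $\omega_w=\exp(\sum_j\lambda_{E_j,w})\nu_w$, up to constants whose product is $1$. Taking out $\zeta(1+\xi)^5$ gives $\gamma=\tau$, which proves (11).

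## 3 - Proof of (6) and (7)

Take any marking and put $C=C_1$. Represent the $P_j$ by primitive vectors, in coordinates where $P_1=(0,0,1)$. For $\mathbf x\in\mathbb Z^3$ let $e_j(\mathbf x)$ be the gcd of the entries of $\mathbf x\wedge P_j$, and let $\sigma_j(\mathbf x):=|\mathbf x\wedge P_j|/|\mathbf x|$. For primitive $\mathbf x$ other than the $\pm P_j$,
$$H_\ell(x)\asymp|\mathbf x|,\qquad H_{E_j}(x)\asymp\frac{e_j(\mathbf x)}{\sigma_j(\mathbf x)},\qquad H(x)\asymp|\mathbf x|^3\prod_j\frac{\sigma_j(\mathbf x)}{e_j(\mathbf x)}.\tag{12}$$
For primitive $\mathbf x$ the pairwise gcds of the $e_j(\mathbf x)$ divide a constant $\Delta$. Call a tuple of positive integers *admissible* if it has this property. The lcm of such a tuple is comparable to its product. So for admissible $(e_j)_{j\in J}$ and non-zero $e_j(\mathbf x')$,
$$e_j\mid d\,e_j(\mathbf x')\text{ for all }j\in J\quad\implies\quad\prod_Je_j\ll d\prod_Je_j(\mathbf x').\tag{13}$$

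Each point of $U(\mathbb Q)$ can be written in four ways as
$$\mathbf x=(yu_1,yu_2,z),\qquad u=(u_1,u_2)\text{ and }v=(y,z)\text{ primitive}.$$
Then $e_1(\mathbf x)=|y|$ and $H_C(x)\asymp|u|$. The singular conics of class $C$ are given by $l_j(u):=u_1P_{j,2}-u_2P_{j,1}=0$ for $2\le j\le5$. Since $y\,l_j(u)$ is an entry of $\mathbf x\wedge P_j$, we have $e_j(\mathbf x)\mid\Delta l_j(u)$. For admissible $\mathbf e=(e_2,\dots,e_5)$ define the lattice
$$\Lambda(u,\mathbf e):=\{v\in\mathbb Z^2:e_j\mid e_j(\mathbf x)\text{ for }2\le j\le5\}.$$
By (13), its non-zero vectors with $y=0$ have $|z|\gg e_2\cdots e_5$. So for any $k\ge1$ the sublattice with $k\mid y$ has determinant $\gg ke_2\cdots e_5$.

Suppose $|\mathbf h(x)-\mathbf r|\le1$. There are $O(R_C^2)$ choices for $u$, and then $O(B^\epsilon)$ choices for $e_j=e_j(\mathbf x)$, $2\le j\le5$. We have $\sigma_j\asymp e_j/R_{E_j}$, and at most one $\sigma_j$ is small. So for some $j\ge2$,
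$$|y|\ll R_{E_1},\qquad|\mathbf x\wedge P_j|\ll R_\ell\prod_{k\ge2}\frac{e_k}{R_{E_k}}.$$
This puts $v$ in a symmetric convex set of area $\ll e_2\cdots e_5B/R_C^2$. A symmetric convex set of area $a$ contains $O(1+a/\det\Lambda)$ primitive vectors of a plane lattice $\Lambda$. Hence there are $O(1+B/R_C^2)$ choices for $v$, and $O(B^\epsilon(R_C^2+B))$ points in all.

Since $R_CR_{-K-C}=B$, we can choose $C$ with $R_C^2\le B$. Summing over $O((\log Y)^6)$ values of $\mathbf r$ gives (6).

For (7), choose the marking so that $L=E_1$. If $w=\infty$, the extra condition gives $|y|\ll R_{E_1}/T$. If $w=p$, it makes $y$ divisible by a fixed power of $p$ of size $\gg T$. Either way the count is
$$\ll B^\epsilon\big(R_C^2+B/T\big).$$
We can also run the argument with $C'=-K-C$ in place of $C$. Now $L$ lies in a singular conic $l_j(u)=0$. So $l_j(u)$ is non-zero, and is either $\ll R_{C'}/T$ or divisible by a fixed power of $p$ of size $\gg T$. This leaves $O(R_{C'}^2/T)$ choices for $u$, and the count is
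$$\ll B^\epsilon\big(R_{C'}^2+B\big)/T.$$
As $\min(R_C^2,R_{C'}^2/T)\le BT^{-1/2}$, we get (7).

## 4 - Proof of (3)

We begin with a smoothing which is also used in §5 and §6. Assume $\|F\|\le1$.

Consider two logarithmic heights for the same class, each coming from generating sections or from a model over $\mathbb Z$ with a Lipschitz metric at infinity. They differ by a finite sum $\sum_wg_w(x)$, where $g_\infty$ is Lipschitz on $S(\mathbb R)$ and $g_p$ is locally constant on $S(\mathbb Q_p)$. Let $\Sigma\ni\infty$ be a finite set of places large enough for the finitely many comparisons made here and in §6. In any marking,
$$\mathbf h(x)=(\log|\mathbf x|)\,\ell-\sum_j\Big(\log\frac{e_j(\mathbf x)}{\sigma_j(\mathbf x)}\Big)E_j+\sum_{w\in\Sigma}\mathbf g_w(x).$$
Fix a Lipschitz $\chi:\mathbb R\to[0,1]$ which is $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. For $T\ge2$ put
$$\chi_T(x):=\prod_L\prod_{w\in\Sigma}\chi\big(\lambda_{L,w}(x)-\log T\big),\qquad N_T(\mathbf r):=\sum_{x\in U(\mathbb Q)}\chi_T(x)F(\mathbf h(x)-\mathbf r).$$
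By (7),
$$c_F(\mathbf r)=N_T(\mathbf r)/B+O\big(B^\epsilon T^{-1/2}\big).\tag{14}$$
We shall always take $T$ to be a small power of $B$, using the same $T$ for $\mathbf r$ and for $\mathbf r+\eta D$.

On the support of $\chi_T$, the point $x$ is at distance $\gg1/T$ from the lines at each place of $\Sigma$. There the inverse of any of our contractions has derivatives $T^{O(1)}$. Viewed on the contracted surface, the real terms above therefore have Lipschitz constant $T^{O(1)}$, and the $p$-adic terms are constant on discs of radius $T^{-O(1)}$. It follows that for primitive $\mathbf x$
$$\chi_T(x)F(\mathbf h(x)-\mathbf r)=W_{\mathbf x}\Big(\frac{\mathbf x}{R_\ell};\frac{e_1(\mathbf x)}{R_{E_1}},\dots,\frac{e_5(\mathbf x)}{R_{E_5}}\Big).\tag{15}$$
Here the function $W_{\mathbf x}$ on $\mathbb R^3\times\mathbb R^5$ depends only on $F$, $T$ and $\mathbf x$ modulo some $q\le T^{O(1)}$. We take it to be zero on imprimitive classes. It satisfies $|W_{\mathbf x}|\le1$ and $\|W_{\mathbf x}\|\le T^{O(1)}$, and
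$$W_{\mathbf x}(\mathbf z;\mathbf t)\ne0\quad\implies\quad[\mathbf z]\in U,\quad|\mathbf z|\asymp1,\quad t_j\asymp\sigma_j(\mathbf z)\gg1/T.\tag{16}$$

Now let $\beta$ and $C=C_1$ be as in (3). There is a $\kappa>0$ such that, for $\mathbf r$ in a small cone about $\beta$,
$$R_C\le B^{1/2-\kappa},\qquad R_L\ge B^\kappa\quad\text{whenever }L\cdot C=1.\tag{17}$$
Write $\mathbf{ef}=(e_jf_j)_j$ and $\mu(\mathbf f)=\prod\mu(f_j)$. Detecting $e_j(\mathbf x)=e_j$ for $j\ge2$ by Möbius inversion gives
$$4N_T(\mathbf r)=\sum_u\sum_{\mathbf e,\mathbf f}\mu(\mathbf f)\sum_{\substack{v\in\Lambda(u,\mathbf{ef})\\ \gcd(y,z)=1}}W_{\mathbf x}\Big(\frac{\mathbf x}{R_\ell};\frac{|y|}{R_{E_1}},\frac{e_2}{R_{E_2}},\dots,\frac{e_5}{R_{E_5}}\Big).$$
Here $u$ is primitive, with $|u|\asymp R_C$ and all $l_j(u)\ne0$. The tuple $\mathbf{ef}$ is admissible, with $e_jf_j\mid\Delta l_j(u)$ and $R_{E_j}/T\ll e_j\ll R_{E_j}$.

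Give the $v$-plane the Euclidean norm $|\mathbf x|/R_\ell$, and let $\rho=\rho(u,\mathbf e)$ be the length of a shortest non-zero vector of $\Lambda(u,\mathbf e)$. For $v$ in a fixed class modulo $q$, the summand has bounded support and Lipschitz constant $T^{O(1)}$ in this norm. Recall that if $\varphi$ has bounded support, its sum over a coset of a plane lattice $\Lambda$ with minimum at least $t$ is
$$\frac1{\det\Lambda}\int\varphi+O\big(\|\varphi\|(1+1/t)\big).$$

Remove the condition $\gcd(y,z)=1$ with a sum $\sum_{d\mid v}\mu(d)$. Write $d=d_1d_2$, where $d_1$ divides $\Delta\prod l_j(u)$ and $d_2$ is coprime to it. The lattice
$$\Lambda(u,\mathbf{ef})\cap d\mathbb Z^2=d_2\big(\Lambda(u,\mathbf{ef})\cap d_1\mathbb Z^2\big)$$
has minimum at least $d_2\rho$. Split it into classes modulo $q$ and replace each sum by its integral. If $d_2\rho\ll1$, the error is $\ll T^{O(1)}/(d_2\rho)$. Otherwise the sum vanishes and the integrals total $O((d_2\rho)^{-2})$. Summing over $d$ and $\mathbf f$, we get
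$$4N_T(\mathbf r)=R_\ell^2\,\mathcal M+O\Big(T^{O(1)}B^\epsilon\sum_{u,\mathbf e}\frac1{\rho(u,\mathbf e)}\Big).\tag{18}$$
Rescaling $v$ by $R_\ell$ in the integrals shows that $\mathcal M$ depends only on $F$, $T$, $R_C$ and $R_{E_2},\dots,R_{E_5}$. None of these changes when $\mathbf r$ is replaced by $\mathbf r+\eta C$, and neither does $R_\ell^2/B$.

To bound the error, write a shortest vector as $dv'$ with $v'$ primitive in $\mathbb Z^2$. Let $x'$ be the point given by $v'$ on the smooth conic over $u$, and let $\mathbf x'$ be the corresponding primitive vector. Then $\rho=d|\mathbf x'|/R_\ell$.

Suppose first that $x'\in U$. By (12) and (13),
$$H(x')\ll\frac{|\mathbf x'|^2|u|}{e_2(\mathbf x')\cdots e_5(\mathbf x')}\ll T^4\rho^2B.$$
The point $x'$ determines $\pm u$. So by (6), the number of such pairs $(u,\mathbf e)$ with $\rho\le t$ is
$$\ll T^5B^\epsilon\min(R_C^2,t^2B).$$
Summing dyadically, these pairs contribute $\ll T^5R_CB^{1/2+\epsilon}$ to $\sum1/\rho$.

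Otherwise $x'$ lies on a line $L$, and $L\cdot C=1$ because the conic is smooth. Up to relabelling there are three cases.

* If $L=E_1$, then $d\gg e_2\cdots e_5$ by (13).
* If $L=\ell-E_2-E_3$, then $e_4(\mathbf x'),e_5(\mathbf x')\ll1$, since the line through $P_2,P_3$ misses $P_4,P_5$. So $d\gg e_4e_5$. Also $|\mathbf x'|\ge|u|$.
* If $L=2\ell-\sum E_j$, then $|\mathbf x'|\asymp|u|^2$, since $\ell$ and $C$ have degrees $2$ and $1$ on $L$.

In each case $1/\rho\ll T^4B/(R_C^2R_L)$, so these pairs contribute $\ll T^4B^{1+\epsilon}/R_L$.

By (17), the error in (18) is $\ll T^{O(1)}B^{1-\kappa+\epsilon}$. With (14) this gives (3).

## 5 - Proof of (4)

For $\mathbf r$ in a small cone about $\beta$, and some $\kappa>0$, we have
$$\prod_{k\ne j}R_{E_k}\le R_\ell B^{-\kappa}\quad\text{for all }j.$$
This time we detect all five of the conditions $e_j(\mathbf x)=e_j$ in (15), so that
$$2N_T(\mathbf r)=\sum_{\mathbf e,\mathbf f}\mu(\mathbf f)\sum_{\substack{\mathbf x\text{ primitive}\\ e_jf_j\mid e_j(\mathbf x)}}W_{\mathbf x}\Big(\frac{\mathbf x}{R_\ell};\frac{e_1}{R_{E_1}},\dots,\frac{e_5}{R_{E_5}}\Big).$$
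Here $\mathbf{ef}$ is admissible and $R_{E_j}/T\ll e_j\ll R_{E_j}$. If the weight is non-zero at a vector $\mathbf x=d_0\mathbf x'$ with $\mathbf x'$ primitive, then (12) and (16) give $x'\in U(\mathbb Q)$ and
$$H(x')\asymp\frac B{d_0^3}\prod_j\frac{e_j}{e_j(\mathbf x')}.\tag{19}$$
Terms with some $f_j>T$ therefore have $H(x)\ll B/T$. By (6) and the divisor bound they contribute $O(B^{1+\epsilon}/T)$.

In the other terms, remove primitivity with a sum $\sum_{d\mid\mathbf x}\mu(d)$. If $d>T$, then $d_0>T$, and (13) and (19) give $H(x')\ll B/d_0^2$. These terms contribute
$$\ll\sum_{d_0>T}\frac{B^{1+\epsilon}}{d_0^2}\ll\frac{B^{1+\epsilon}}T.$$

For $d,f_j\le T$, the vector $\mathbf x$ runs over a lattice of determinant at least $\operatorname{lcm}(e_1,\dots,e_5)^2\gg\prod e_j^2$. Its intersection with $q\mathbb Z^3$ contains the three independent vectors
$$dq\Big(\prod_{k\ne j}e_kf_k\Big)P_j\qquad(j=1,2,3),$$
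each of length at most $T^{O(1)}R_\ell B^{-\kappa}$. Split into classes modulo $q$ and replace each sum by its integral. The total cost is
$$\ll T^{O(1)}B^{-\kappa}\sum_{\mathbf e}\frac{R_\ell^3}{\prod e_j^2}\ll T^{O(1)}B^{1-\kappa}.$$
The integrals add up to $R_\ell^3$ times a quantity depending only on $F$, $T$ and the $R_{E_j}$. Neither this quantity nor $R_\ell^3/B$ changes when $\mathbf r$ is replaced by $\mathbf r+\eta\ell$. With (14) this gives (4).

## 6 - Proof that (8) $\implies$ (5)

Choose a line $E$ with $E\cdot C=0$. Contracting it gives the split quintic del Pezzo surface, together with a rational point $P_0$ off its ten lines.

This surface has a smooth projective model over $\mathbb Z$, namely the fine moduli space of five ordered points on $\mathbb P^1$ of which no three coincide. This is the space of [13] with all weights $1/2$, and it underlies the torsor used in [17] and [4]. The ten lines $L_{ij}$ are the loci where two of the points coincide.

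Call a tuple $\mathbf v=(v_1,\dots,v_5)$ of primitive vectors in $\mathbb Z^2$ *stable at $p$* if no three of them are proportional modulo $p$. Each $x\in U(\mathbb Q)$ comes from a tuple which is stable at every prime, and this tuple is unique up to $GL_2(\mathbb Z)$ and the signs of the $v_i$. So $x$ corresponds to $32$ free orbits of $SL_2(\mathbb Z)$.

Let $\boldsymbol\theta$ be such a tuple for $P_0$, and let $\Omega(n)\subset\mathbb P^1(\mathbb Z/n)^5$ be its orbit under $PGL_2(\mathbb Z/n)$. Then $\#\Omega(n)\le n^3$, and $x\equiv P_0\pmod n$ exactly when $\mathbf v$ reduces into $\Omega(n)$. Let $e(x)$ be the largest such $n$, and put $a_{ij}:=\det(v_i,v_j)$. On the model blown up along $P_0$, the finite parts of the heights of $L_{ij}$ and $E$ are $|a_{ij}|$ and $e(x)$. So, up to locally constant functions at the primes of $\Sigma$,
$$\mathbf h(x)\cdot L_{ij}=\log|a_{ij}|+\lambda_{L_{ij},\infty}(x),\qquad\mathbf h(x)\cdot E=\log e(x)+\lambda_{E,\infty}(x).\tag{20}$$

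The relations among the $L_{ij}$ come from the cross-ratios $a_{ij}a_{kl}/(a_{ik}a_{jl})$. Thus $\operatorname{Pic}(S)\otimes\mathbb Q$ has a basis $M_1,\dots,M_5,E$ with
$$L_{ij}=M_i+M_j,\qquad-K=2\sum M_i-E.$$
The conic bundle of $C$ forgets one of the five points, say the first. So $C\cdot M_1=1$, and $C$ is orthogonal to the other basis elements. Put $X_i:=R_{M_i}$ and $R:=R_E$, so that $B=(X_1\cdots X_5)^2/R$.

Let $T=B^\kappa$, with $\kappa>0$ to be chosen. Since $-K\cdot M_i=1/2$ and $-K\cdot E=1$, there is a cone about $-K$ on which
$$T^{-1}\ll X_i^2/R\ll T,\qquad T^{-5}B\ll R^4\ll T^5B.$$
As with (15), equation (20) gives
$$\chi_T(x)F(\mathbf h(x)-\mathbf r)=V_{\mathbf v}\Big(\frac{v_1}{X_1},\dots,\frac{v_5}{X_5};\frac{e(x)}R\Big).$$
The function $V_{\mathbf v}$ depends only on $F$, $T$ and the image of $\mathbf v$ in $\mathbb P^1(\mathbb Z/q)^5$, for some $q\le T^{O(1)}$. We take it to be zero if this image is unstable. It is bounded by $1$, and it is a function of the ten determinants and the last variable, with Lipschitz constant $T^{O(1)}$. It vanishes unless these eleven quantities are $\gg1/T$ and $\ll1$ in absolute value.

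Detect $e(x)=e$ by summing $\mu(f)$ over the $f$ for which $\mathbf v$ reduces into $\Omega(ef)$. By (20), a non-zero term has $H(x)\asymp Be/e(x)\le B/f$. So by (6) the terms with $f>T$ contribute $O(B^{1+\epsilon}/T)$.

Next, keeping the $v_i$ primitive, detect stability by summing $\mu(m)$ over the $m$ such that $\mathbf v$ is unstable at every $p\mid m$. We show that the terms with $m>T^{160}$ can be dropped.

A given $\mathbf v$ has $O(B^\epsilon)$ squarefree values of $m$, since they divide $\prod a_{ij}$. If $m>T^{160}$, then one of the ten triples, say $v_1,v_2,v_3$, has $k:=\gcd(a_{12},a_{13})>T^{16}$. Using $SL_2(\mathbb Z)$ we can arrange that
$$v_1=(1,0),\qquad v_2=(s_2,a_{12}),\qquad v_3=(s_3,a_{13}),\qquad0\le s_2<|a_{12}|.$$
Then $a_{23}=s_2a_{13}-s_3a_{12}$. So $k\mid a_{23}$, and the three determinants allow at most $k$ orbits. The number of orbits of such triples is therefore
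$$\ll\sum_{k>T^{16}}k\cdot\frac{(X_1X_2X_3)^2}{k^3}\ll R^3T^{-13}.$$

Fix the triple and one of the $O(RT)$ pairs $(e,f)$. Since $\theta_1,\theta_2,\theta_3$ are pairwise independent over $\mathbb Q$, a matrix fixing their classes in $\mathbb P^1(\mathbb Z/ef)$ is scalar modulo a divisor of $ef$ with bounded cofactor. So the triple leaves $O(1)$ possibilities for the image of $\mathbf v$ in $\Omega(ef)$.

Each possibility puts $v_4$ in a lattice of determinant $ef\gg R/T$. The bounds on $a_{14}$ and $a_{24}$ put $v_4$ in a symmetric parallelogram of area $\ll X_1X_2X_4^2/|a_{12}|\ll T^2R$. As $v_4$ is primitive, it has $O(T^3)$ possible values, and the same holds for $v_5$. So the terms with $m>T^{160}$ contribute $\ll B^\epsilon R^4T^{-6}\ll B^{1+\epsilon}/T$.

We now unfold the sum over orbits. Normalise Haar measure on $G$ so that $SL_2(\mathbb Z)$ has covolume $1$, and fix $\psi\in C_c^\infty(G)$ with integral $1$. For $\mathbf w\in(\mathbb R^2)^5$ put
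$$\widetilde V_{\mathbf v}(\mathbf w;t):=V_{\mathbf v}(\mathbf w;t)\,\psi\begin{pmatrix}w_1\\ w_2/\det(w_1,w_2)\end{pmatrix}.$$
Then $\int_G\widetilde V_{\mathbf v}(\mathbf wg;t)\,dg=V_{\mathbf v}(\mathbf w;t)$. On the support, $w_1$ and $w_2$ are bounded, and the other $w_i$ are $O(T)$ by Cramer's rule. Also $\|\widetilde V_{\mathbf v}\|\le T^{O(1)}$. With $n:=efmq$ we obtain
$$32N_T(\mathbf r)=\sum_{e,f,m}\mu(f)\mu(m)\sum_{\boldsymbol\zeta}\int_{\Gamma(n)\backslash G}\sum_{\mathbf v\equiv\boldsymbol\zeta}\widetilde V_{\boldsymbol\zeta}\Big(\frac{v_1g}{X_1},\dots,\frac{v_5g}{X_5};\frac eR\Big)dg+O\Big(\frac{B^{1+\epsilon}}T\Big).$$
Here $R/T\ll e\ll R$, $f\le T$ and $m\le T^{160}$. The tuple $\boldsymbol\zeta$ runs over the elements of $\mathbb P^1(\mathbb Z/n)^5$ which reduce into $\Omega(ef)$ and are unstable at every $p\mid m$.

There are at most $T^{O(1)}R^3$ such $\boldsymbol\zeta$. Representing them by primitive vectors, we have
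$$\gcd\big(n,\det(\zeta_i,\zeta_j)\big)\le mq\,|\det(\theta_i,\theta_j)|\le T^{O(1)}.$$
Also $\sqrt n/X_i$ and its reciprocal are at most $T^{O(1)}$. So (8) applies with $A=T^{O(1)}$, and the errors add up to $O(T^{O(1)}R^{4-\delta_0})$. None of these exponents depends on $\kappa$, so this is $O(B/T)$ if $\kappa$ is small enough.

The main terms add up to
$$(X_1\cdots X_5)^2\sum_{e,f,m}\mu(f)\mu(m)\frac{\varrho(n)^5}{n^5}\sum_{\boldsymbol\zeta}\int\widetilde V_{\boldsymbol\zeta}(\mathbf w;e/R)\,d\mathbf w.$$
This is $B$ times a quantity depending only on $F$, $T$ and $R$. Since $R$ does not change when $\mathbf r$ is replaced by $\mathbf r+\eta C$, (14) gives (5).

## 7 - Proof of (8)

Let $\mathcal X:=SL_2(\mathbb Z)\backslash G$ be the space of unimodular plane lattices, and embed $G$ diagonally in $G^5$. Its Lie algebra has trivial centraliser, so Theorem 1.3 of [10] applies and says the following.

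> There are $\delta_1,V_0>0$ and a Sobolev norm $\mathcal S$ with this property. Let $x_0G\subset\mathcal X^5$ be a closed orbit of finite volume, and let $V\ge V_0$. Then there is a subgroup $G\subseteq G'\subseteq G^5$ such that $x_0G'$ is closed and has volume at most $V$, and such that the averages of any $f\in C_c^\infty(\mathcal X^5)$ over $x_0G$ and over $x_0G'$ differ by at most $V^{-\delta_1}\mathcal S(f)$.

The norm $\mathcal S$ involves boundedly many derivatives, weighted by a fixed power of the height in the cusp.

For $k\mid n$ define
$$x_i(k):=k^{-1/2}\{v\in\mathbb Z^2:k\mid\det(v,\zeta_i)\}\in\mathcal X.$$
This lattice is fixed by $\Gamma(n)$. Let $Y\ge2$, take divisors $n_i\ge n/Y$ of $n$, and let $x_0:=(x_i(n_i))_i$. The orbit $x_0G$ has finite volume, and so is closed.

The Lie algebra of an intermediate group $G'$ is a module for the diagonal $\mathfrak{sl}_2$. It therefore equals $\mathfrak{sl}_2\otimes\mathcal A$ for a subspace $\mathcal A\subseteq\mathbb R^5$. This subspace contains $(1,\dots,1)$ and is closed under coordinatewise multiplication. Hence the identity component of $G'$ is a product of diagonal copies of $G$, one for each block of a partition of $\{1,\dots,5\}$.

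If $G'\ne G^5$, some block contains two indices $i\ne j$. Then the volume of $x_0G'$ is $\gg[\Gamma_i:\Gamma_i\cap\Gamma_j]$, where $\Gamma_i$ is the stabiliser of $x_i(n_i)$. The map $v\mapsto v+\det(v,\zeta_i)\zeta_i$ lies in $\Gamma_i$, and its $k$-th power lies in $\Gamma_j$ only if $n_j\mid k\det(\zeta_i,\zeta_j)^2$. So the index is at least $n/(YA^2)$.

Taking $V$ to be a small multiple of $n/(YA^2)$ therefore forces $G'=G^5$. We conclude that
$$\int_{\Gamma(n)\backslash G}\prod_if_i\big(x_i(n_i)g\big)dg=\prod_i\int_{\mathcal X}f_i+O\big((AY)^{O(1)}n^{-\delta_1}\big),\tag{21}$$
provided that each $f_i$ is supported on lattices of minimum $\gg Y^{-2}$ and that its derivatives of each fixed order are $(AY)^{O(1)}$. If $V<V_0$, then (21) is trivial.

Suppose now that $W=\prod\varphi_i(v_i)$, where $\varphi_i$ is smooth, is supported in the disc of radius $A$, and has $j$-th derivatives $\ll_jA^j$. The integrand in (8) is then $\prod\Theta_i(g)$, where $\Theta_i$ is the sum over $v_i$. This sum runs over primitive vectors of a unimodular lattice, so
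$$\Theta_i\ll A^2.\tag{22}$$
Write $\widehat\varphi(x)$ for the sum of $\varphi$ over the non-zero vectors of $x\in\mathcal X$. Möbius inversion gives
$$\Theta_i(g)=\sum_d\mu(d)\,\widehat{\varphi_{i,d}}\Big(x_i\Big(\frac n{(d,n)}\Big)g\Big),\qquad\varphi_{i,d}(v):=\varphi_i\Big(\frac{d\,v}{\sqrt{(d,n)}}\Big).$$
Siegel's mean value formula says that $\int_{\mathcal X}\widehat\varphi=\int\varphi$. It shows that $\Theta_i$ has mean $\varrho(n)\int\varphi_i$. It also shows that the terms with $d>Y$ have $L^1$ norm
$$\ll A^2\sum_{d>Y}\frac{(d,n)}{d^2}\ll\frac{A^2n^\epsilon}Y.$$

Multiply each remaining term by a smooth cutoff on $\mathcal X$ with bounded derivatives, equal to $1$ on lattices of minimum at least $Y^{-2}$ and supported on those of minimum $\gg Y^{-2}$. The lattices of minimum at most $t$ have measure $O(t^2)$, and on a lattice of minimum $t$ we have $\widehat{\varphi_{i,d}}\ll A^2+A/t$. So the cutoff costs $O(A^2Y^{-2})$ in $L^1$ for each $d$. We obtain a sum $\Theta_i^Y$ of at most $Y$ functions of the kind allowed in (21), with
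$$\|\Theta_i-\Theta_i^Y\|_{L^1}\ll A^2n^\epsilon/Y,\qquad\Theta_i^Y\ll A^2Y^3.\tag{23}$$

Replace $\Theta_1,\dots,\Theta_5$ in turn by $\Theta_i^{Y_i}$, where $Y_i:=Y^{4^{i-1}}$. By (22) and (23), the $i$-th replacement changes both $\int\prod\Theta_i$ and $\prod\int\Theta_i$ by
$$\ll A^{10}n^\epsilon\,\frac{(Y_1\cdots Y_{i-1})^3}{Y_i}=\frac{A^{10}n^\epsilon}Y.$$
Expanding the new product and applying (21), with $Y_5$ in place of $Y$, we get
$$\int\prod_i\Theta_i=\varrho(n)^5\prod_i\int\varphi_i+O\Big(A^{O(1)}\big(n^\epsilon Y^{-1}+Y^{O(1)}n^{-\delta_1}\big)\Big).$$
Taking $Y$ to be a small power of $n$ proves (8) for these $W$.

For general $W$, take a smooth partition of unity of mesh $\eta\le1$ on $\mathbb R^2$. It expresses $W$ as a combination of $O((A/\eta)^{10})$ products of the above kind, with coefficients $O(A)$ and with $O(A/\eta)$ in place of $A$. The remainder is $O(A\eta)$ and is supported in a ball of radius $O(A)$. By the count behind (22), this remainder contributes $O(A^{O(1)}\eta)$ to each side of (8). Taking $\eta$ to be a small negative power of $n$, and decreasing $\delta_0$, we get (8).
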